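\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb E}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cS{\mathcal S}
\def\cP{\mathcal P}
\def\one{\mathbf 1}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[Nearly optimal compressed sensing on lower sets]{Compressed sensing of high-dimensional polynomial expansions on lower sets with nearly optimal sample complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many random samples weighted $\ell_1$ minimization needs in order to recover best lower $s$-term approximations of functions of $d$ variables, uniformly over all functions. We prove that $Cs^\beta\log(sd)(\log\log 4s)^6$ samples suffice, where $\beta=\log3/\log2$ for Chebyshev expansions and $\beta=2$ for Legendre expansions. When $d$ is a power of $s$, the previous bound was $Cs^\beta\log^4s$. For $d\ge s^3$, no linear measurements and no decoder can improve on our count by more than the $\log\log$ factor. We also prove that every orthonormal system of $N$ functions bounded by $\Theta$ has the restricted isometry property of order $s$ with constant $\delta$ after $C\delta^{-2}\Theta^2s\log(2\Theta^2s)\log(eN/s)$ independent samples. This estimate is sharp in $s$, $N$ and $\delta$ simultaneously.
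\end{abstract}

\maketitle

\section{Introduction}

Quantities of interest derived from parameterized PDEs often have compressible polynomial expansions, and each evaluation of such a quantity is expensive. Compressed sensing is therefore a natural way to approximate them. Let $g=\sum_{\nu\in\mathbb N_0^d}c_\nu\Psi_\nu$ be the expansion of a function on $[-1,1]^d$ in the tensor Chebyshev or Legendre basis, orthonormal for the corresponding product probability measure $\varrho$. One selects a set $\mathcal J$ of $N$ indices, draws $y_1,\dots,y_m$ independently from $\varrho$, and looks for a sparse approximate solution of $Az=\tilde g$, where
\begin{equation}\label{eq:A}
A=m^{-1/2}\big(\Psi_\nu(y_i)\big)_{i\le m,\ \nu\in\mathcal J},\qquad
\tilde g=m^{-1/2}\big(g(y_i)\big)_{i\le m}.
\end{equation}
The standard theory requires $m$ to exceed $\Theta^2s$, where $\Theta=\max_{\nu}\|\Psi_\nu\|_\infty$ is large in high dimensions. Chkifa, Dexter, Tran and Webster \cite{CDTW} reduced this cost by exploiting the following structure.

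\begin{definition}[Lower set]
A set $\Lambda\subset\mathbb N_0^d$ is lower if, together with any $\nu$, it contains every $\mu$ such that $\mu_j\le\nu_j$ for all $j$.
\end{definition}

Every lower set of at most $s$ indices lies in the hyperbolic cross $\cH_s=\{\nu:\prod_j(\nu_j+1)\le s\}$. With the weights $\omega_\nu=\|\Psi_\nu\|_\infty$, let $K(s)$ be the largest value of $\sum_{\nu\in\Lambda}\omega_\nu^2$ over these sets. By \cite[Section 3]{CDTW},
\begin{equation}\label{eq:Ks}
K(s)\le s^\beta,\qquad\text{and}\qquad K(s)\ge s^\beta/4\ \text{ if } s\le2^{d+1},
\end{equation}
where $\beta=\log3/\log2$ for the Chebyshev basis and $\beta=2$ for the Legendre basis. The main estimate of \cite{CDTW} gives the restricted isometry property (RIP) with constant $\delta$ once
\begin{equation}\label{eq:oldRIP}
m\ge C\delta^{-6}K\log^2(K/\delta^2)\log(4N).
\end{equation}
Here $K=\Theta^2s$ for the standard RIP and $K=K(s)$ for its lower version. We omit the failure probability in this introduction. It follows that weighted $\ell_1$ minimization on $\cH_s$ recovers best lower $s$-term approximations when $m\ge Cs^\beta\log^2(s)(\log s+d)$. The best uniform guarantee in the later literature that we know of \cite{BDJR,ABW} is
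\begin{equation}\label{eq:oldrec}
m\ge Cs^\beta\log^2(s)\min\{\log s+d,\ \log(s)\log(2d)\}.
\end{equation}

We improve both \eqref{eq:oldRIP} and \eqref{eq:oldrec}.
\begin{enumerate}
\item[1.] For arbitrary bounded orthonormal systems and weights, Theorem \ref{thm:rip} replaces \eqref{eq:oldRIP} by
\[
m\ge C\delta^{-2}K\log(2K)\log\Big(e+K^{-1}\sum\nolimits_{\nu\in\mathcal J}\omega_\nu^2\Big).
\]
The Walsh system shows that this order is sharp, including the dependence on $\delta$.
\item[2.] For Chebyshev and Legendre polynomials we go below this general limit. By Theorems \ref{thm:main} and \ref{thm:rec}, uniform recovery holds as soon as
\begin{equation}\label{eq:new}
m\ge Cs^\beta\log(sd)(\log\log4s)^6 .
\end{equation}
\item[3.] For $d\ge s^3$, every method with the same error bound needs $m\ge cs^\beta\log(sd)$ linear measurements (Proposition \ref{prop:opt}).
\end{enumerate}
When $d$ is a power of $s$, the logarithmic factor is $\log^4s$ in \eqref{eq:oldrec}. The sharp RIP estimate reduces it to $\log^3s$, and \eqref{eq:new} reduces it to $(\log s)^{1+o(1)}$.

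\subsection{Related works}
The proof of \eqref{eq:oldRIP} extends Bourgain's level set argument \cite{Bou}. Haviv and Regev \cite{HR} obtained the same logarithms for unitary matrices. Brugiapaglia, Dirksen, Jung and Rauhut \cite{BDJR} proved the bound $C\delta^{-2}K\log^2(K/\delta)\log(eN)$ for general and weighted systems.

The closest work to Theorem \ref{thm:rip} is that of Burstein, Iosevich and Krause \cite{BIK}. For random subsets of the rows of an orthogonal matrix with unimodular entries, they prove that $C\delta^{-5}s\log(2s/\delta)\log(2eN/s)$ rows suffice. At fixed $\delta$ this matches the lower bound of \cite{BLLMR}. They remark that $\delta^{-5}$ can be lowered to $\delta^{-2}\log(2/\delta)$, and leave the sharp dependence open. Theorem \ref{thm:rip} determines it for independent samples. Their central idea is that one relative entropy pays for the corrections made at all amplitudes; see also \cite{BIK2}. We use this idea in both of our proofs, and Lemma \ref{lem:descent} is a variant of their construction.

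General RIP bounds do not give \eqref{eq:new}, since $\log\#\cH_s$ is itself of order $\log(s)\log(d)$ for $d\ge s$. This factor also appears in Adcock's guarantee for one fixed function \cite{Adc}. Like the small-ball approach to sparse recovery \cite{LM}, we prove only a lower isometry bound. The weighted framework is due to Rauhut and Ward \cite{RW}. We also use Maurey's empirical method, and a fourth moment inequality in the spirit of global hypercontractivity \cite{KLLM}.

\subsection{Notation and preliminaries}
The letters $c,C$ denote positive absolute constants that may change from line to line. We write $\|\nu\|_0=\#\supp(\nu)$, $\phi_\nu=\Psi_\nu/\omega_\nu$ and $f_z=\sum_\nu z_\nu\Psi_\nu$. The weighted norm is $\|f_z\|_{\omega,1}=\|z\|_{\omega,1}=\sum_\nu\omega_\nu|z_\nu|$. The part of $g$ indexed by $\Lambda$ is $g_\Lambda$, and $P_mh=\frac1m\sum_ih(y_i)$.

We use symmetrization, the contraction principle, and the Bernstein, bounded differences and Efron--Stein inequalities in their standard forms \cite{BLM}. We also use Bousquet's inequality \cite[Theorem 12.5]{BLM}. Let $Z$ be the supremum of $|P_mh-\int h|$, or of $\int h-P_mh$, over a separable family with $0\le h\le K$ and $\int h\le1$. Then, with probability at least $1-\gamma$,
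\begin{equation}\label{eq:bousquet}
Z\le\E Z+C\sqrt{(1+\E Z)K\log(1/\gamma)/m}+CK\log(1/\gamma)/m .
\end{equation}

\subsection{Organization}
Section \ref{sec:rip} presents the general RIP estimate. Section \ref{sec:lower} gives the stronger result for polynomial systems, and Section \ref{sec:rec} applies it to weighted $\ell_1$ minimization. The two sampling theorems are proved in full in the Appendix.

\section{Sharp RIP estimate for bounded orthonormal systems}\label{sec:rip}

In this section $\{\Psi_\nu\}_{\nu\in\mathcal J}$ is any finite complex orthonormal system on a probability space, and the weights satisfy $\omega_\nu\ge\|\Psi_\nu\|_\infty$. For $K\ge1$ put
\[
\Delta_K=\sup\big\{\big|\|Az\|_2^2-\|z\|_2^2\big|:\ \|z\|_2\le1,\ \|z\|_{\omega,1}\le\sqrt K\big\},\qquad N_\omega=\sum_{\nu\in\mathcal J}\omega_\nu^2 .
\]
The restricted isometry constant $\delta_s$ is the same supremum taken over $s$-sparse unit vectors.

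\begin{theorem}\label{thm:rip}
Let $\Gamma=K\log(2K)\log(e+N_\omega/K)$. Then
\[
\E\Delta_K\le C\big(\sqrt{\Gamma/m}+\Gamma/m\big).
\]
If $\delta,\gamma\in(0,1)$ and $m\ge C\delta^{-2}(\Gamma+K\log(1/\gamma))$, then $\Delta_K\le\delta$ with probability at least $1-\gamma$.
\end{theorem}

\noindent\textit{Sketch of proof.}
Approximating the values of $f_z$ to relative accuracy $\delta$ leads to losses in $\delta$. We use approximation only to find a set that contains $\{|f_z|>t\}$ and is essentially contained in $\{|f_z|>t/2\}$. On that set the contraction principle handles the exact values. Summing the contraction bounds over dyadic $t$ costs a factor $\log(2K)$, and so does describing the sets. These two costs add. The details are in Appendix \ref{app:rip}. \hfill$\blacksquare$

\begin{remark}
The choice $\omega_\nu=\Theta$, $K=\Theta^2s$ gives $\delta_s\le\delta$ under the condition
\[
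m\ge C\delta^{-2}\Theta^2s\big(\log(2\Theta^2s)\log(eN/s)+\log(1/\gamma)\big).
\]
For Chebyshev and Legendre systems, the lower RIP of \cite{CDTW} concerns vectors with $\sum_{\nu\in\supp z}\omega_\nu^2\le K(s)$. By the Cauchy--Schwarz inequality it is covered by the choice $K=K(s)$.
\end{remark}

The next statement adds the dependence on the distortion to the subspace obstruction of \cite{BLLMR}.

\begin{proposition}
For the Walsh system on $\mathbb F_2^n$, with $N=2^n$ and $4\le s\le N$,
\[
\E\delta_s\ge c\min\big\{1,\sqrt{s\log(s)\log(eN/s)/m}\big\}.
\]
\end{proposition}

\begin{proof}
We may assume $\E\delta_s\le1/4$, so that $\delta_s\le1/2$ with probability at least $1/2$. Let $k=\lfloor\log_2s\rfloor-1$. There are $M\ge2^{k(n-k)}$ subspaces $V$ of codimension $k$. Each $h_V=2^k\one_V$ equals $f_z^2$ for a $2^k$-sparse unit vector $z$. For $V\ne V'$, the function $h_V-h_{V'}$ is $s$-sparse and has squared norm at least $2^k$. Thus, when $\delta_s\le1/2$, the vectors $(h_V(y_i))_i$ are separated in $\ell_2$ by $a=\sqrt{2^{k-1}m}$ and bounded in $\ell_\infty$ by $b=2^k$. For such vectors, Sudakov minoration for Bernoulli processes \cite{Tal} gives
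\[
\E_\varepsilon\max_V\sum_i\varepsilon_ih_V(y_i)\ge c\min\{a\sqrt{\log M},\,a^2/b\}.
\]
The left side is unchanged if $h_V$ is replaced by $h_V-1$. By desymmetrization its expectation is at most $2m\E\delta_s$.
\end{proof}

\section{Sparse recovery on lower sets}\label{sec:lower}

We return to the Chebyshev and Legendre systems, with $\mathcal J=\cH_s$ and $\omega_\nu=\|\Psi_\nu\|_\infty$. Our main result is the following robust null space inequality.

\begin{theorem}\label{thm:main}
Let $s\ge2$, $d\ge1$, $0<\gamma<1$ and
\begin{equation}\label{eq:m}
m\ge Cs^\beta\big(\log(sd)(\log\log4s)^6+\log(1/\gamma)\big).
\end{equation}
Then, with probability at least $1-\gamma$,
\begin{equation}\label{eq:nsp}
\|z\|_2\le64\|Az\|_2+\frac{\|z\|_{\omega,1}}{4s^{\beta/2}}\qquad\text{for all }z\in\C^{\cH_s}.
\end{equation}
\end{theorem}

\noindent\textit{Sketch of proof.}
There are three steps, carried out in Appendices \ref{app:env} and \ref{app:main}.
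\begin{enumerate}
\item[1.] A basis function with many active variables splits into a uniformly small part and a part whose linear combinations are small in $L^2$. No such splitting exists for the Walsh system.
\item[2.] Using this and the independence of the coordinates, we enclose most of each set $\{|f_z|>t\}$ in a slightly larger set that has a short description. Inside it, one correction in the entropy argument costs a power of $\log\log s$ instead of $\log s$.
\item[3.] On any subset of the sample, a basis function is small unless almost all of its variables belong to a short list. This lowers the entropy of the relevant dictionary from $\log N$ to nearly $\log(sd)$. \hfill$\blacksquare$
\end{enumerate}

\section{Weighted $\ell_1$ minimization on lower sets}\label{sec:rec}

We use the decoder of \cite{CDTW}. Given a tolerance $\zeta$, let $g^\#=f_{c^\#}$, where $c^\#$ solves
\begin{equation}\label{eq:bp}
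\min_{z\in\C^{\cH_s}}\|z\|_{\omega,1}\quad\text{subject to}\quad\|Az-\tilde g\|_2\le\zeta .
\end{equation}
Let $\sigma_s(g)$ be the minimum of $\|g-g_\Lambda\|_{\omega,1}$ over lower sets with $\#\Lambda\le s$, and write $c=(c_\nu)_{\nu\in\cH_s}$.

\begin{theorem}\label{thm:rec}
Under \eqref{eq:m}, the following holds with probability at least $1-\gamma$. For every $g$ with $\|g\|_{\omega,1}<\infty$ and every $\zeta\ge\max\{\|Ac-\tilde g\|_2,\|g_{\cH_s^c}\|_2\}$,
\begin{align*}
\|g-g^\#\|_\infty\le\|g-g^\#\|_{\omega,1}&\le5\sigma_s(g)+C\zeta\sqrt{K(s)},\\
\|g-g^\#\|_2&\le\sigma_s(g)/\sqrt{K(s)}+C\zeta .
\end{align*}
The value $\zeta=\|g_{\cH_s^c}\|_{\omega,1}$ is always admissible.
\end{theorem}

\begin{proof}
Let $\Lambda$ attain $\sigma_s(g)$, and put $v=c-c^\#$. Then $\|Av\|_2\le2\zeta$. Since $\|c^\#\|_{\omega,1}\le\|c\|_{\omega,1}$,
\[
\|v\|_{\omega,1}\le2\|v_\Lambda\|_{\omega,1}+2\sigma_s(g)\le2\sqrt{K(s)}\,\|v\|_2+2\sigma_s(g).
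\]
By \eqref{eq:nsp} and \eqref{eq:Ks}, $\|v\|_2\le128\zeta+\|v\|_{\omega,1}/(4\sqrt{K(s)})$. Hence $\|v\|_{\omega,1}\le4\sigma_s(g)+512\zeta\sqrt{K(s)}$ and $\|v\|_2\le\sigma_s(g)/\sqrt{K(s)}+256\zeta$. It remains to add the tail $g_{\cH_s^c}$, whose two norms are at most $\sigma_s(g)$ and $\zeta$.
\end{proof}

The classical bound for Gelfand widths shows that \eqref{eq:m} is nearly necessary.

\begin{proposition}\label{prop:opt}
Let $d\ge s^3$. Suppose that $m$ fixed linear measurements and some decoder give $\|g-g^\#\|_2\le B\sigma_s(g)/\sqrt{K(s)}$ for all $g$ in the span of $\{\Psi_\nu\}_{\nu\in\cH_s}$. If $s\ge s_0(B)$, then $m\ge c(B)s^\beta\log(sd)$.
\end{proposition}

\begin{proof}
The decoder maps zero data to zero. The vectors $z\in\R^d$ for which $\sum_jz_j\Psi_{e_j}$ has zero measurements form a subspace of codimension at most $2m$. By \eqref{eq:Ks}, they satisfy $\|z\|_2\le4Bs^{-\beta/2}\|z\|_1$. By \cite{GG}, a subspace of codimension at most $n<d$ contains some $z\ne0$ with $\|z\|_2\ge c\min\{1,\sqrt{\log(ed/n)/n}\}\|z\|_1$. This proves the claim if $2m\le d^{5/6}$. Otherwise $2m>s^2d^{1/6}$, which also suffices.
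\end{proof}

\section{Concluding remarks}

We have determined the worst-case order of the restricted isometry constants of uniformly bounded orthonormal systems. For $d\ge s^3$ we have also determined the sample complexity of lower $s$-term recovery, up to a power of $\log\log s$. We do not know whether that factor can be removed, or whether $\log(sd)$ can be replaced by $\log(2d)$ for smaller $d$. Theorem \ref{thm:main} is one-sided, and we do not claim the upper isometry bound under \eqref{eq:m}. The constants in its proof are very large, so it describes the order of growth rather than a practical sample size.

\appendix
\section{Proofs of the sampling theorems}

All function classes below are compact and finite-dimensional. When bounding expected suprema or infima we may therefore assume that they are finite.

\subsection{Supporting lemmas}
A \emph{code} is a countable set of words $w$, each describing a set or a function, with numbers $\cost(w)\ge0$ such that $\sum_we^{-\cost(w)}\le1$. The cost of an object is the cost of the word used for it. A choice among $n$ alternatives costs $\log n$, and an arbitrary positive integer $n$ costs $2\log(2n)$. The costs of successive choices add, even if later alternatives depend on earlier choices. A code never depends on the function being approximated. Only the chosen word does.

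\begin{lemma}\label{lem:union}
If $\E e^{X_w}\le2$ for every word $w$, then there is a random variable $\xi\ge0$ with $\E\xi\le2$ such that $X_w\le\cost(w)+\xi$ for all $w$.
\end{lemma}

\begin{proof}
Take $\xi=\sum_we^{X_w-\cost(w)}$.
\end{proof}

The next lemma is the entropic descent of \cite{BIK}, with two changes. Corrections are located by waiting times, and the dictionary may vary between stages.

\begin{lemma}\label{lem:descent}
Let $t_j=2^{-j}t_0$ with $0<t_0\le b$, and let $\pi$ be a positive probability vector on a finite set of labels. For each $j\ge0$, let a finite set $I_j$, a number $\eta_j\in(0,1/2]$ and functions $\chi^j_a:I_j\to[-b,b]$ be given. There are codes, depending on an independent random seed, with the following property. For every probability vector $p$ with $\KL(p\|\pi)\le\kappa$, where $\kappa\ge1$, there are functions $g_j$ such that
\[
\#\Big\{i\in I_j:\Big|\sum_ap_a\chi_a^j(i)-g_j(i)\Big|>t_j\Big\}\le\eta_j\#I_j,
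\]
and the costs $H_j$ of $(g_0,\dots,g_j)$ satisfy, for every $n$,
\[
\E_{\rm seed}\sum_{j\le n}t_j^2H_j\le Cb^2\kappa\max_{j\le n}\log(1/\eta_j).
\]
The $j$th code uses only the data of stages $0,\dots,j$.
\end{lemma}

\begin{proof}
The seed is an array of independent uniform variables, which we convert into a stream of independent uniform elements of $I_j$ for each $j$. We maintain one probability vector $q$, initially $\pi$. At stage $j$ write $f=\sum_ap_a\chi_a^j$ and $g=\sum_aq_a\chi_a^j$. As long as $|f-g|>t_j$ at more than $\eta_j\#I_j$ points, advance in the stream to the next such point $i$. With $\epsilon=\sgn(f(i)-g(i))$, multiply each $q_a$ by $\exp(\epsilon t_j\chi_a^j(i)/b^2)$ and normalize. When the stage ends, put $g_j=g$.

By Hoeffding's lemma, an update lowers $\KL(p\|q)$ by at least
\[
\frac{t_j}{b^2}|f(i)-g(i)|-\frac{t_j^2}{2b^2}\ge\frac{t_j^2}{2b^2}.
\]
So the numbers $T_j$ of updates satisfy $\sum_jt_j^2T_j\le2b^2\kappa$.

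The signs, the waiting times and the ends of the stages determine $g_0,\dots,g_j$. Each waiting time has conditional mean at most $1/\eta_j$. By Jensen's inequality, the record of stage $j$ has a cost $h_j$ with $\E h_j\le C(1+\log(1/\eta_j)\E T_j)$. Finally $H_j=h_0+\dots+h_j$, so $\sum_{j\le n}t_j^2H_j\le\frac43\sum_{j\le n}t_j^2h_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rip}}\label{app:rip}
Let $\cF$ consist of the functions $\Re f_z$ with $\|z\|_2\le1$ and $\|z\|_{\omega,1}\le\sqrt K$. It also contains the functions $\Im f_z$. Hence $\E\Delta_K\le2Y$, where $Y=\E\sup_{\cF}|P_mf^2-\int f^2|$.

\textbf{Step 1: a fixed set of sample points.}
Put $b=\sqrt{2K}$. Write $z_\nu=\sum_{r=0}^3x_{\nu r}\mathrm i^r$, using the positive and negative parts of $\Re z_\nu$ and $\Im z_\nu$. Then $\Re f_z$ is a convex combination of the functions $b\Re(\mathrm i^r\phi_\nu)$, with weights $p_{\nu r}=\omega_\nu x_{\nu r}/b$, and of the zero function. Let $\pi$ give these functions the masses $\omega_\nu^2/(8N_\omega)$ and $1/2$. Then
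\[
\KL(p\|\pi)\le\log\sum_ap_a^2/\pi_a\le\kappa:=\log(e+4N_\omega/K).
\]
Fix the sample, and let $\varepsilon_i$ be independent signs. Apply the entropy inequality $\sum_ap_aX_a\le\kappa+\log\sum_a\pi_ae^{X_a}$ with $X_a$ a multiple of the absolute Rademacher sum of the $a$th function. Taking expectations and optimizing the multiple gives, for $I\subset\{1,\dots,m\}$,
\begin{equation}\label{eq:rad}
\E_\varepsilon\sup_{\cF}\Big|\sum_{i\in I}\varepsilon_if(y_i)\Big|\le Cb\sqrt{\kappa\#I}.
\end{equation}
Let $t_j=2^{-j}b$ and $J=\lceil\log_2b\rceil$. For $|x|\le b$,
\[
x^2=\min(x^2,t_J^2)+\sum_{j=1}^J\psi_j(x),\qquad\psi_j(x)=\min(x^2,4t_j^2)-\min(x^2,t_j^2).
\]
The function $\psi_j$ vanishes on $[-t_j,t_j]$, is $4t_j$-Lipschitz, and is bounded by $3t_j^2$. Put $S_j(I)=\sup_\cF|\sum_{i\in I}\varepsilon_i\psi_j(f(y_i))|$. Contraction and \eqref{eq:rad} give $\E_\varepsilon S_j(I)\le Ct_jb\sqrt{\kappa\#I}$. By bounded differences,
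\[
\E_\varepsilon\exp\big(c(S_j(I)-\E_\varepsilon S_j(I))^2/(t_j^4\#I)\big)\le2 .
\]
Lemma \ref{lem:union} now shows that all sets $I$ of any code independent of the signs satisfy
\begin{equation}\label{eq:oneset}
S_j(I)\le C(t_j^2\#I)^{1/2}\big(b^2\kappa+t_j^2(\cost(I)+\xi)\big)^{1/2},\qquad\E\xi\le2.
\end{equation}

\textbf{Step 2: covering the level sets.}
Let $Q=\sup_\cF\sum_if(y_i)^2$ and fix $f\in\cF$. Apply Lemma \ref{lem:descent} on the whole sample, with $\eta_n=b^{-2}64^{-n}$. Let $X_n=\{i:|f(y_i)-g_n(i)|>t_n\}$. For $1\le j\le J$ and $n\ge j+3$ define
\[
I_{j,n}=\{i:|g_n(i)|>t_j-3t_n\}\setminus\bigcup_{j+3\le n'<n}I_{j,n'} .
\]
This set costs at most $H_n$. Since $X_n$ is empty for large $n$, the disjoint sets $I_{j,n}$, $n\ge j+3$, cover $\{i:|f(y_i)|>t_j\}$.

A point of $I_{j,n}\setminus X_n$ has $|f(y_i)|>t_j-4t_n$. For $n=j+3$ this says $|f(y_i)|>t_j/2$. For $n>j+3$, a point of $I_{j,n}\setminus X_{n-1}$ has $|f(y_i)|\le t_j-2t_{n-1}=t_j-4t_n$, so $I_{j,n}\subset X_n\cup X_{n-1}$. It follows that
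\[
\sum_{j=1}^Jt_j^2\#I_{j,j+r}\le C64^{-r}(Q+m)\qquad(r\ge3).
\]
Lemma \ref{lem:descent} also gives $\E_{\rm seed}\sum_{j=1}^Jt_j^2H_{j+r}\le C4^rb^2\kappa(J+r)$.

\textbf{Step 3: summation.}
Let $f$ maximize $|\sum_i\varepsilon_if(y_i)^2|$. This $f$ is independent of the seed. The term $\min(x^2,t_J^2)$ is $2$-Lipschitz, so by \eqref{eq:rad} it contributes at most $Cb\sqrt{\kappa m}$ in expectation. For the other terms apply \eqref{eq:oneset} to each $I_{j,j+r}$, and use the Cauchy--Schwarz inequality in $j$. We obtain
\[
\E_\varepsilon\sup_\cF\Big|\sum_i\varepsilon_if(y_i)^2\Big|
\le C\sqrt{Q+m}\sum_{r\ge3}8^{-r}\big(4^rb^2\kappa(J+r)\big)^{1/2}\le C\sqrt{\Gamma(Q+m)}.
\]
Since $\E Q\le m(1+Y)$, symmetrization gives $Y\le C\sqrt{\Gamma(2+Y)/m}$. This proves the bound in expectation. The probability estimate follows from \eqref{eq:bousquet}. \qed

\subsection{Level sets of polynomials}\label{app:env}
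From now on the system is Chebyshev or Legendre, and
\[
K=64s^\beta,\qquad L=\log K,\qquad\ell=\log L,\qquad D=\log(Kd).
\]
We assume that $s$ exceeds a large absolute constant. The notation $o(1)$ refers to $s\to\infty$, uniformly in everything else. A \emph{level} is a number $t=2^{-j}\sqrt K\ge1/4$ with $j\ge0$. There are at most $CL$ levels. In this subsection $y_j$ is the $j$th coordinate of $y$, and $y_u=(y_j)_{j\in u}$.

Every $\nu\in\cH_s$ has $\|\nu\|_0\le L$. The number of indices in $\cH_s$ with a given support of size $r$ is at most
\begin{equation}\label{eq:count}
\min\Big\{s^2\Big(\sum_{n\ge2}n^{-2}\Big)^r,\ s\Big(\sum_{n=2}^sn^{-1}\Big)^r\Big\}\le\min\{s^2,sL^r\}.
\end{equation}
In particular $\log N\le CLD$. Let $\cF$ now be the class of real functions
\[
f=\sum_{\nu\in\cH_s}x_\nu\phi_\nu,\qquad\sum_\nu|x_\nu|\le\sqrt K,\qquad\|f\|_2=1 .
\]

\begin{proposition}\label{prop:env}
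There is a deterministic code of sets for each level such that every $f\in\cF$ admits sets $E_t$ with
\begin{equation}\label{eq:env}
\varrho(E_t)\le e^{C\ell^3}t^{-2},\qquad\sum_tt^2\cost(E_t)\le CKD\ell^6,
\end{equation}
and $\sum_tt^2\varrho(\{|f|>t\}\setminus E_t)\le1/25$.
\end{proposition}

The proof uses three lemmas. Put $k_*=L^{0.9}$ in the Chebyshev case. In the Legendre case put $k_*=\lceil C_1\ell\rceil$, with a sufficiently large absolute constant $C_1$.

\begin{lemma}\label{lem:split}
The functions $\phi_\nu$ with $\nu\in\cH_s$ and $\|\nu\|_0>k_*$ can be written as $\phi_\nu'+\phi_\nu''$, where
\[
\|\phi_\nu'\|_\infty\le L^{-2},\qquad\Big\|\sum_\nu z_\nu\omega_\nu\phi_\nu''\Big\|_2\le L^{-2}\|z\|_2\quad\text{for all }z.
\]
\end{lemma}

\begin{proof}
We first find $\theta\in(0,1/2]$, a set of \emph{good} degrees $n\ge1$, and univariate functions $\tau_n$ of mean zero such that
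\begin{equation}\label{eq:tau}
\|\tau_n\|_\infty\le\theta,\quad\|\phi_n-\tau_n\|_\infty\le1-\theta\quad(n\text{ good}),\qquad
\Big\|\sum_nz_n\omega_n\tau_n\Big\|_2\le\frac\theta{50}\|z\|_2 .
\end{equation}
For the other degrees we set $\tau_n=0$.

\emph{Legendre case.} Here $\phi_n$ is the classical polynomial $P_n$, and all degrees are good. Let $a=10^{-5}$, and define $\theta$ by
\[
1-2\theta=\sup\{|P_n(y)|:\ n\ge1,\ n^2(1-|y|)\ge a\}.
\]
To see that $\theta>0$, recall from \cite{Sze} that
\begin{equation}\label{eq:bern}
|P_n(\cos\vartheta)|\le C(n\vartheta)^{-1/2}\qquad(0<\vartheta\le\pi/2),
\end{equation}
that $|P_n|<1$ on $(-1,1)$, and that $P_n(\cos(x/n))\to J_0(x)$ locally uniformly. Along an admissible sequence with $|P_n(\cos\vartheta)|\to1$, the product $n\vartheta$ would stay in a compact subset of $(0,\infty)$. This is impossible for bounded $n$. It is also impossible for $n\to\infty$, because $|J_0(x)|<1$ for $x>0$.

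Define
\[
\tau_n(y)=\theta\sgn(y)^n\big(\one_{[0,a]}-\one_{(a,2a]}\big)\big(n^2(1-|y|)\big).
\]
Markov's inequality $|P_n'|\le n^2$ gives $\sgn(y)^nP_n(y)\in[1-a,1]$ when $n^2(1-|y|)\le a$. The first two bounds in \eqref{eq:tau} follow. Since $\omega_n^2\le3n$,
\[
\omega_n\omega_{n'}|\langle\tau_n,\tau_{n'}\rangle|\le6a\theta^2/\max(n,n').
\]
By Hardy's inequality the matrix $(1/\max(n,n'))$ has norm at most $4$. As $24a\le50^{-2}$, the third bound follows.

\emph{Chebyshev case.} Here $\phi_n(\cos\vartheta)=\cos n\vartheta$. Call $n$ good if $\log n\le2L^{0.1}$. Let $\mathcal Q$ consist of the first $q=\lceil10^4L^{0.1}\rceil$ odd primes, and set
\[
\theta=(\max\mathcal Q)^{-2}\ge L^{-1/4},\qquad\tau_n=\frac\theta q\sum_{l\in\mathcal Q}\phi_{ln}.
\]
The inequality $1-\cos lx\le l^2(1-\cos x)$ gives $-\theta\le\cos x-\theta\cos lx\le1-\theta$ on $[0,\pi/2]$. Since $l$ is odd, $|\cos x-\theta\cos lx|\le1-\theta$ for all $x$. Averaging over $l$ gives the second bound in \eqref{eq:tau}. A frequency $ln$ with $n$ good has at most $4L^{0.1}$ prime factors. By orthogonality and the Cauchy--Schwarz inequality,
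\[
\Big\|\sum_nz_n\omega_n\tau_n\Big\|_2^2\le\frac{\theta^2}{q^2}\cdot4L^{0.1}\cdot q\|z\|_2^2\le\frac{\theta^2}{2500}\|z\|_2^2 .
\]

\emph{Tensorization.} Let $\nu$ have support $u$ of size $r>k_*$. In both cases at least $r/2$ of its nonzero entries are good, because $\sum_{j\in u}\log\nu_j\le L$. Expand
\[
\phi_\nu=\sum_{v\subset u}\ \prod_{j\in v}\tau_{\nu_j}(y_j)\prod_{j\in u\setminus v}(\phi_{\nu_j}-\tau_{\nu_j})(y_j).
\]
Let $\phi_\nu'$ collect the terms with $\#v<\theta r/4$. Its supremum is at most the probability that a binomial variable with at least $r/2$ trials and parameter $\theta$ is below $\theta r/4$. This probability is at most $e^{-\theta r/16}$.

For fixed $u$, the map $z\mapsto\sum_{\supp\nu=u}z_\nu\omega_\nu\phi_\nu''$ is a sum of restrictions of tensor product operators. With $\alpha=\theta/50$, its norm is at most
\[
\sum_{\#v\ge\theta r/4}\alpha^{\#v}(1+\alpha)^{r-\#v}\le2^{-\theta r/4}(1+3\alpha)^r\le e^{-\theta r/16}.
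\]
Different supports give orthogonal functions, since every factor has mean zero. Finally $e^{-\theta k_*/16}\le L^{-2}$.
\end{proof}

\begin{lemma}\label{lem:maurey}
Fix $b,\epsilon,\lambda>0$ and at most $N$ real functions $\chi_a$ bounded by $1$. Let $h=\sum_ax_a\chi_a$, where $\sum_a|x_a|\le b$, and suppose that $\sum_a|x_a|\chi_a^2\le\epsilon b$ outside a set of measure $K^{-4}$. Then there is a set $B$ such that
\[
\{|h|>\lambda\}\subset B\subset\{|h|>\lambda/2\}\quad\text{outside a set of measure }2K^{-4}.
\]
Its cost is $0$ if $\lambda\ge b$, and at most $C(\epsilon b^2/\lambda^2+b/\lambda)L^2D$ otherwise.
\end{lemma}

\begin{proof}
If $\lambda\ge b$, take $B=\emptyset$. Otherwise average $n=\lceil CL(\epsilon b^2/\lambda^2+b/\lambda)\rceil$ independent random functions, each equal to $b\sgn(x_a)\chi_a$ with probability $|x_a|/b$ and to zero with the remaining probability. By Bernstein's inequality and Fubini's theorem, some outcome $g$ satisfies $|g-h|\le\lambda/4$ outside a set of measure $2K^{-4}$. Take $B=\{|g|>3\lambda/4\}$, at cost $n\log(2N+1)$.
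\end{proof}

\begin{lemma}\label{lem:square}
Let $V$ be a set of coordinates and $h=\sum_uh_u$, where $u$ runs over the subsets of $V^c$ of size at most $k$. Assume that $\|h\|_2\le1$ and that $h_u$ is a bounded real function of $(y_V,y_u)$ with mean zero in each $y_j$, $j\in u$. Put
\[
W^2=\sum_u\sum_{U\subset u}\E[h_u^2\mid y_V,y_U].
\]
\begin{enumerate}
\item[(a)] We have $\int W^2\le2^k$ and $\varrho(|h|>t,\,W\le\lambda)\le18^k\lambda^2/t^4$ for all $t,\lambda>0$.
\item[(b)] Let $k\le C\ell$, let $t$ be a level, and put $\lambda=t/(5^kL)$. Suppose that finitely many coded sets $B_\alpha$ and numbers $c_\alpha\ge0$ satisfy $\sum_\alpha c_\alpha\varrho(B_\alpha)\le C2^k$ and
\[
W^2\le\lambda^2/2+\sum_\alpha c_\alpha\one_{B_\alpha}\quad\text{outside a set of measure }K^{-2}.
\]
Then there is a set $E_t$ with $\varrho(E_t)\le L^Ct^{-2}$, $t^2\varrho(\{|h|>t/4\}\setminus E_t)\le CL^{-2}$ and
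\[
\cost(E_t)\le1+4\sum_\alpha\min\{1,8Lc_\alpha/\lambda^2\}\,(1+\cost(B_\alpha)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first bound follows from the orthogonality of the $h_u$. Let $y'$ be an independent copy of $y$, with expectation $\E'$. Put
\[
\tilde h_u=\sum_{U\subset u}(-1)^{\#(u\setminus U)}h_u(y_V,y_U,y'_{u\setminus U}),\qquad\tilde h=\sum_u\tilde h_u,\qquad S^2=\sum_u\tilde h_u^2 .
\]
The mean zero conditions give $\E'\tilde h=h$ and $\E'S^2=W^2$. For $j\notin V$, exchanging $y_j$ and $y_j'$ changes the sign of $\tilde h_u$ if $j\in u$ and leaves it unchanged otherwise. Under random exchanges, $\tilde h$ is therefore a Rademacher polynomial of degree at most $k$ with second moment $S^2$. By Bonami's inequality \cite{BLM}, its fourth moment is at most $9^kS^4$. Hence $\E[\tilde h^4/S^2]\le18^k$, with the convention $0/0=0$. The Cauchy--Schwarz inequality gives $h^4\le(\E'\tilde h^2)^2\le W^2\,\E'[\tilde h^4/S^2]$. Integrating over $\{W\le\lambda\}$ proves the claim.

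(b) Select each $B_\alpha$ independently with probability $\min\{1,8Lc_\alpha/\lambda^2\}$, and let $E_t$ be the union of the selected sets. A nonexceptional point with $W>\lambda$ is missed with probability at most $e^{-4L}=K^{-4}$. The expected measure of $E_t$ is at most $CL2^k/\lambda^2$. For some selection, the missed measure, the measure of $E_t$ and the total cost are all at most four times their expectations. Now apply (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:env}]
Say that $h$ is \emph{enclosed} if it admits sets satisfying \eqref{eq:env} and $\sum_tt^2\varrho(\{|h|>t/4\}\setminus E_t)\le1/100$. Taking unions, it suffices to write $f$ as a sum of four enclosed functions.

\textbf{Step 1: many active variables.}
By Lemma \ref{lem:split}, $f=f'+f''+f_0$, where $f_0$ collects the terms with $\|\nu\|_0\le k_*$. Since $\|f''\|_2\le L^{-2}$, empty sets enclose $f''$. We have $\|f'\|_2\le2$. Apply Lemma \ref{lem:maurey} to $f'$ with $\chi_\nu=L^2\phi_\nu'$, $b=\sqrt K/L^2$, $\epsilon=1$ and $\lambda=t/4$. It gives $\varrho(E_t)\le Ct^{-2}$ and $t^2\cost(E_t)\le CKD/L^2$, so $f'$ is enclosed. It remains to split $f_0$ into two enclosed functions.

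\textbf{Step 2: the Legendre case.}
Put $k=k_*$. There is a partition $\cP$ of $[-1,1]$ into $M\le L^C$ intervals on each of which every $P_n$, $n<s$, oscillates by at most $L^{-3}$. Indeed, let $\epsilon=cL^{-3}$. Cut the range $0\le\vartheta\le\pi/2$ of $\vartheta=\arccos y$ at the points $(\epsilon/s)(1+\epsilon^3)^i$, $i\ge0$, and reflect. By \eqref{eq:bern} and $|\frac{d}{d\vartheta}P_n(\cos\vartheta)|\le n$, the oscillation is at most $\epsilon$ on the first interval and at most $\min\{n\vartheta\epsilon^3,C(n\vartheta)^{-1/2}\}\le C\epsilon$ on the others.

Let $h=\E[f_0\mid\cP^d]$. For $\|\nu\|_0\le k$ we have $\|\phi_\nu-\E[\phi_\nu\mid\cP^d]\|_\infty\le L^{-2}$. So $f_0-h$ is enclosed in the same way as $f'$. Grouping terms by support gives $h=\sum_uh_u$ as in Lemma \ref{lem:square}, with $V=\emptyset$ and $\sum_u\|h_u\|_\infty\le\sqrt K$. A \emph{$U$-cell} is a set obtained by prescribing an interval of $\cP$ for each coordinate in $U$.

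\emph{Low levels.} We have $W^2=\sum_\alpha c_\alpha\one_{B_\alpha}$, where $\alpha$ specifies $u$, a subset $U\subset u$ and a $U$-cell $B_\alpha$, and $c_\alpha\le\|h_u\|_\infty^2$. Thus $\sum_\alpha\sqrt{c_\alpha}\le(2M)^k\sqrt K$. Each cell costs at most $k\log(dM+1)$. Lemma \ref{lem:square}(b) and the inequality $\min\{1,x\}\le\sqrt x$ give
\[
\cost(E_t)\le e^{C_2\ell^2}D\sqrt K/t .
\]
We use these sets for $t\le t_*:=e^{-C_2\ell^2}\sqrt K$. Over these levels, $\sum t^2\cost(E_t)\le2KD$ and $\sum t^2\varrho(\{|h|>t/4\}\setminus E_t)=o(1)$.

\emph{High levels.} There are at most $C\ell^2$ levels $t>t_*$. Put $\iota_j=\sum_{u\ni j}\|h_u\|_\infty$, so that $\sum_j\iota_j\le k\sqrt K$. For a small absolute constant $c_0$, let
\[
V_t=\{j:\iota_j>c_0t^2/(\ell^3\sqrt K)\},\qquad r=h-\E[h\mid y_{V_t}].
\]
Changing a coordinate $j\notin V_t$ changes $r$ by at most $2\iota_j$. Also $\varsigma^2:=4\sum_{j\notin V_t}\iota_j^2\le Cc_0t^2/\ell^2$. Apply the Efron--Stein inequality conditionally on $y_{V_t}$, using $(x^2-x'^2)_+\le2|x||x-x'|$. It gives
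\[
\E[r^2\mid y_{V_t}]\le\varsigma^2,\qquad\operatorname{Var}(r^2\mid y_{V_t})\le4\varsigma^2\,\E[r^2\mid y_{V_t}].
\]
Since $\|r\|_2\le1$, we get $\int r^4\le5\varsigma^2$, and so $t^2\varrho(|r|>t/8)\le Cc_0/\ell^2$. Fix $c_0$ so that the sum of these terms over the high levels is at most $1/200$.

Now $\#V_t\le CK\ell^4/t^2\le e^{C\ell^2}$. The sum $\E[h\mid y_{V_t}]=\sum_{u\subset V_t}h_u$ has at most $n=(\#V_t+1)^k\le e^{C\ell^3}$ terms. On a $u$-cell of measure at least $(8n/t)^2$ we have $|h_u|\le t/(8n)$, because $\|h_u\|_2\le1$. Let $E_t$ be the union of all $u$-cells of smaller measure, over $u\subset V_t$ with $\#u\le k$. Then
\[
\varrho(E_t)\le nM^k(8n/t)^2,\qquad\{|h|>t/4\}\setminus E_t\subset\{|r|>t/8\}.
\]
The set $E_t$ is determined by $V_t$, so $t^2\cost(E_t)\le CKD\ell^4$. Summing over the high levels shows that $h$ is enclosed.

\textbf{Step 3: the Chebyshev case.}
All sums in this step run over the indices of $f_0$. Put $k=\lceil3\log_2L\rceil$, $\iota_j=\sum_{\nu_j\ne0}|x_\nu|$ and $V=\{j:\iota_j>L^{-9}\sqrt K\}$. Since $\sum_j\iota_j\le L\sqrt K$, we have $\#V\le L^{10}$. Write $f_0=h+h^\circ$, where $h$ collects the terms with at most $k$ active variables outside $V$.

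\emph{The function $h^\circ$.} Over its indices, the sum $\sum|x_\nu|\phi_\nu^2$ is at most $\sum|x_\nu|\prod_{j\notin V}\phi_{\nu_j}(y_j)^2$. The latter has mean at most $2^{-k}\sqrt K\le L^{-3}\sqrt K$. It has bounded differences $\iota_j$, $j\notin V$, whose squares sum to at most $L^{-8}K$. It is therefore at most $2L^{-3}\sqrt K$ outside a set of measure $e^{-2L^2}\le K^{-4}$. For $t\le s^{0.6}$ we use Lemma \ref{lem:maurey} with $b=\sqrt K$, $\epsilon=2L^{-3}$ and $\lambda=t/4$. Since $\sqrt K\ge s^{0.79}$,
\[
t^2\cost(E_t)\le C(KL^{-3}+t\sqrt K)L^2D\le CKD/L .
\]
For $t>s^{0.6}$ we take $E_t=\emptyset$. By \eqref{eq:count}, the part $h_u^\circ$ with support $u$ satisfies $\|h^\circ_u\|_\infty^2\le s(2L)^{k_*}\|h_u^\circ\|_2^2$. Apply Lemma \ref{lem:square}(a) with $\emptyset$ and $k_*$ in place of $V$ and $k$. There $W^2\le s(4L)^{k_*}$ everywhere, so $t^2\varrho(|h^\circ|>t/4)\le s^{1+o(1)}/t^2$. The sum over these levels is $o(1)$, and $h^\circ$ is enclosed.

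\emph{The function $h$.} Group its terms by their support $u$ outside $V$, and form $W$ as in Lemma \ref{lem:square}. Parseval's identity in the variables $y_{u\setminus U}$ gives a finite sum
\[
W^2=\sum_na_np_n^2,\qquad a_n\ge0,\qquad\sum_na_n\le2^k,\qquad\|p_n\|_2=1 .
\]
Each $p_n$ involves at most $\#V+k$ variables, and only indices $\nu\in\cH_s$ with $\|\nu\|_0\le k_*$. By \eqref{eq:count} and the Cauchy--Schwarz inequality,
\[
\|p_n\|_{\omega,1}^2\le s\big(2L(\#V+k+1)\big)^{k_*}\le s^{1.1}.
\]
Fix a level $t$, and put $\lambda=t/(5^kL)$ and $\rho_0^2=2^{-k-2}\lambda^2$. Let $\rho$ run over the $O(L)$ numbers $2^i\rho_0<s^{0.55}$, $i\ge0$. Then
\[
W^2\le\lambda^2/4+\sum_{n,\rho}4a_n\rho^2\,\one_{\{|p_n|>\rho\}}.
\]
For $\alpha=(n,\rho)$ put $c_\alpha=4a_n\rho^2$. Replace $\{|p_n|>\rho\}$ by the set $B_\alpha$ of Lemma \ref{lem:maurey}, with $b=s^{0.55}$ and $\epsilon=1$. Including the choice of $\rho$, this set costs at most $Cs^{1.1}\rho^{-2}L^2D$.

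The replacement causes an error whose integral is at most $2K^{-4}\sum_\alpha c_\alpha\le K^{-3}$. This error exceeds $\lambda^2/4$ only on a set of measure at most $K^{-2}$. Moreover $\sum_\alpha c_\alpha\varrho(B_\alpha)\le C2^k$. So Lemma \ref{lem:square}(b) applies, and gives $t^2\cost(E_t)\le t^2+L^Cs^{1.1}D$. The sum over all levels is at most $CKD$, and $h$ is enclosed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}
It suffices to show that, with probability at least $1-\gamma$,
\begin{equation}\label{eq:goal}
\inf_{f\in\cF}P_mf^2\ge10^{-3}.
\end{equation}
Indeed, every real $z$ then satisfies $\|z\|_2\le32\|Az\|_2$ or $\|z\|_2\le\|z\|_{\omega,1}/\sqrt K$. Since $A$ is real, applying this to $\Re z$ and $\Im z$ gives \eqref{eq:nsp}. For bounded $s$ we have $\log N_\omega\le C\log(2d)$, and \eqref{eq:goal} follows from Theorem \ref{thm:rip}. So we assume that $s$ is large.

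We first take $m=\lceil C_0KD\ell^6\rceil$, with $C_0\ge1$ to be chosen. We may assume $C_0\le K$. Then $\log(4m)\le CD$, and no constant in Steps 1--3 depends on $C_0$.

Replace each set $E_t$ of Proposition \ref{prop:env} by $\bigcup_{t'\ge t}E_{t'}$, described by the words of all levels $t'\ge t$. By geometric summation, \eqref{eq:env} still holds. Put
\[
G_f=\sum_tt^2\,\one_{E_t\cap\{|f|>t\}}\le2K .
\]
The smallest level is below $1/2$, so $\sum_tt^2\varrho(|f|>t)\ge\frac14\int_{|f|>1/2}f^2\ge\frac3{16}$. Hence $\int G_f\ge1/8$.

Draw $2m$ independent points $y_1,\dots,y_{2m}$, and let $I_t=\{i:y_i\in E_t\}$. For a fixed set $E$, the variable $X=\#\{i:y_i\in E\}-4m\varrho(E)$ satisfies $\E e^X\le1$. Lemma \ref{lem:union} and \eqref{eq:env} therefore give
\begin{equation}\label{eq:size}
\E\sup_{\cF}\sum_tt^2\#I_t\le me^{C_3\ell^3}.
\end{equation}
Set $\eta=L^{-3}e^{-C_3\ell^3}$ and $k_1=\lceil\log_2(1/\eta)\rceil\le C\ell^3$.

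\textbf{Step 1: reducing the dictionary.}
There are at most $e^{k_1D}$ indices $\mu\in\cH_s$ with $\|\mu\|_0=k_1$. Each satisfies $\int\phi_\mu^2\le2^{-k_1}\le\eta$. Call such an index \emph{heavy} on $I\subset\{1,\dots,2m\}$ if
\[
\sum_{i\in I}\phi_\mu(y_i)^2>3\eta\#I+2k_1D .
\]
For fixed $I$ and $\mu$, exponential Markov shows that this has probability at most $\exp(-\eta\#I-2k_1D)$. Indices with disjoint supports give independent events. Let $n=\lceil\eta^{-1}\log(4m)\rceil$. The probability that some $I$ has $n$ heavy indices with disjoint supports is at most
\[
\sum_{r\ge1}(2m)^re^{nk_1D}e^{-n\eta r-2nk_1D}\le K^{-2}.
\]
Let $\mathcal G$ be the complementary event. On $\mathcal G$, choose for each $I$ a maximal family of heavy indices with disjoint supports. The union $V(I)$ of these supports has at most $nk_1$ elements and meets the support of every index that is heavy on $I$.

Let $\cS_t$ consist of the $\nu\in\cH_s$ with fewer than $k_1$ active variables outside $\bigcup_{t'\ge t}V(I_{t'})$. These sets grow as $t$ decreases. By \eqref{eq:count} and the inequality $L\log D\le L\ell+D$,
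\[
\log\#\cS_t\le2\log s+L\log(1+CLnk_1)+k_1\log(d+1)\le\kappa:=C\ell^3D .
\]
If $\nu\in\cH_s\setminus\cS_t$, restrict $\nu$ to $k_1$ of its active variables outside $V(I_t)$. The resulting index $\mu$ is not heavy on $I_t$, and $|\phi_\nu|\le|\phi_\mu|$. Thus
\begin{equation}\label{eq:light}
\sum_{i\in I_t}\phi_\nu(y_i)^2\le v_t:=3\eta\#I_t+2k_1D\qquad(\nu\in\cH_s\setminus\cS_t).
\end{equation}

\textbf{Step 2: approximating $f$ on $I_t$.}
Fix $2m$ points for which $\mathcal G$ holds. The codes may now depend on these points. Number the elements of $\bigcup_t\cS_t$ in order of first appearance as $t$ decreases, breaking ties by a fixed rule. Use the labels $0,\pm1,\dots,\pm\lfloor e^\kappa\rfloor$, with $\pi$ uniform. At level $t$, the label $\pm a$ stands for $\pm\sqrt K\phi_\nu$ if $a\le\#\cS_t$ and $\nu$ is the $a$th index. All other labels stand for zero.

Give the label $\pm a$ of the $a$th index $\nu$ the mass $(\pm x_\nu)_+/\sqrt K$, and put the remaining mass on $0$. This single vector $p$ represents $f_{\cS_t}$ at every level $t$, and $\KL(p\|\pi)\le C\kappa$. The data of all levels $t'\ge t$ are determined by the word for $E_t$. So Lemma \ref{lem:descent} gives functions $g_t'$ with $|f_{\cS_t}-g_t'|\le t/8$ at all but $\eta\#I_t$ points of $I_t$. Their additional costs $H_t$ satisfy
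\[
\E_{\rm seed}\sum_tt^2H_t\le CK\kappa\log(1/\eta)\le CKD\ell^6 .
\]

For $f-f_{\cS_t}$, average $n_t=\lfloor K/(t^2L^2)\rfloor$ random terms as in the proof of Lemma \ref{lem:maurey}. If $n_t=0$, use the zero function. By \eqref{eq:light}, some outcome $g_t''$ satisfies
\[
\sum_{i\in I_t}(f-f_{\cS_t}-g_t'')(y_i)^2\le\frac{Kv_t}{\max(n_t,1)}\le\min\{K,2t^2L^2\}\,v_t .
\]
It costs $n_t\log(2N+1)\le CKD/(t^2L)$.

Put $g_t=g_t'+g_t''$, and define
\[
X_t=\{i\in I_t:|f(y_i)-g_t(i)|>t/4\},\qquad B_t=\{i\in I_t:|g_t(i)|>3t/4\}.
\]
Since $\sum_t\min\{K,2t^2L^2\}\le CK\ell$, we have shown that
\begin{equation}\label{eq:two}
\begin{aligned}
\sum_tt^2\#X_t&\le C\eta L^2\sum_tt^2\#I_t+CKD\ell^4,\\
\E_{\rm seed}\sum_tt^2\cost(B_t)&\le CKD\ell^6 .
\end{aligned}
\end{equation}

\textbf{Step 3: splitting the sample.}
Let $\Sigma$ contain one element of each pair $\{i,i+m\}$, chosen by independent fair coins. For a fixed set $B$, the variable $X=\frac12(\#(B\setminus\Sigma)-3\#(B\cap\Sigma))$ satisfies $\E e^X\le1$, because $e^{1/2}+e^{-3/2}\le2$. Apply Lemma \ref{lem:union} conditionally on the points and the seed. For all $f$ simultaneously,
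\[
\#(B_t\setminus\Sigma)\le3\#(B_t\cap\Sigma)+2\cost(B_t)+2\xi_t,\qquad\E\xi_t\le2 .
\]
Outside $X_t$, the set $B_t$ contains $\{i\in I_t:|f(y_i)|>t\}$ and is contained in $\{i:|f(y_i)|>t/2\}$. Multiplying by $t^2$ and summing, we obtain on $\mathcal G$
\[
\sum_{i\notin\Sigma}G_f(y_i)\le16\sum_{i\in\Sigma}f(y_i)^2+\sum_tt^2\big(4\#X_t+2\cost(B_t)+2\xi_t\big).
\]
Now let $f\in\cF$ minimize $\sum_{i\in\Sigma}f(y_i)^2$. This $f$ is independent of the seed and of the $m$ points outside $\Sigma$. So the left side has expectation at least $m/8$, of which $\mathcal G^c$ contributes at most $2m/K$. By \eqref{eq:size} and \eqref{eq:two},
\[
\frac18\le16\,\E\inf_\cF P_mf^2+\frac CL+\frac C{C_0}.
\]
Choosing first $C_0$ and then $s$ large gives $\E\inf_\cF P_mf^2\ge1/256$.

For larger $m$, split the sample into blocks of the size just considered. This gives $\E\inf_\cF P_mf^2\ge1/512$. Finally apply \eqref{eq:bousquet} to $Z=\sup_\cF(1-P_mf^2)$. Since $m\ge CK\log(1/\gamma)$, we obtain \eqref{eq:goal}. \qed

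\end{document}
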